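\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title[The optimal exponent in character bounds]{The optimal exponent in character bounds for compact simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an element $g$ of a compact simple Lie group, let $E(g)$ be the smallest number such that $|\chi(g)|\le\chi(1)^{E(g)}$ for all irreducible characters $\chi$. In \cite{AGKL} the asymptotics of $E(g)$ in large rank is found for elements with large trace. We find it for all elements: if $N$ is the dimension of the vector representation, then $E(g)=\max_{k\ge1}\frac1k\log_N|\tr g^k|+o(1)$ uniformly in $g$. In particular, the trace alone determines the exponent as long as $|\tr g|\ge\sqrt N$, and this range is optimal. We also obtain the sharp threshold for $L^2$-mixing of a conjugacy class random walk in a bounded number of steps.
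\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Character exponents}
Let $G$ be a compact connected simple Lie group. The {\bf character exponent} of $g\in G$ is
$$
E(g):=\sup_{\chi\ne1}\frac{\log|\chi(g)|}{\log\chi(1)},
$$
where $\chi$ runs over the nontrivial irreducible characters of $G$. We will study $E(g)$ when the rank of $G$ is large. So let $G$ be one of the groups $SU(N)$, $Sp(N)$, $SO(N)$, ${\rm Spin}(N)$, where $N$ is always the dimension of the vector representation, and let $\tr$ denote the trace in this representation. Every compact connected simple Lie group of rank $>8$ is a quotient of one of these.

Bounds of the form $|\chi(g)|\le\chi(1)^E$ are a basic tool in the study of random walks, products of conjugacy classes and word maps. For symmetric groups, Larsen and Shalev \cite{LS}, extending work of Fomin and Lulov \cite{FL}, gave such a bound in terms of the numbers of short cycles of a permutation. For finite classical groups, $1-E(g)$ was determined up to a constant factor by Larsen and Tiep \cite{LT}.

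The compact case was recently taken up by Avni, Glazer, Keevash and Lifshitz \cite{AGKL}.\footnote{They write $\varepsilon(g)$ for $1-E(g)$.} Let $G$ be $SU(N)$, $Sp(N)$ or $SO(N)$, of rank $n\to\infty$, and let $t:=\max(1,|\tr g|)$. By \cite{AGKL}, Theorem 1.3, the number $1-E(g)$ is within a constant factor of $1-\log_Nt$, and there is an absolute constant $\alpha>0$ such that
\begin{equation}\label{agkl}
1-E(g)=(1+o(1))(1-\log_Nt)\quad\text{uniformly for }t>n^{1-\alpha}.
\end{equation}
At the other extreme, by \cite{AGKL}, Theorem 1.5, for every $\eta>0$ and large $N$ one has $E(g)\le\eta$ if $|\tr g^k|<N^{c\eta}$ for $1\le k\le M(\eta)$, where $c=10^{-6}$. It is also pointed out there that \eqref{agkl} fails for a traceless involution. This leaves open the problem of finding the asymptotics of $E(g)$ for a general element.

\subsection{Traces of powers}
The answer is given by the number
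$$
\beta(g):=\max_{k\ge1}\frac{\log_N|\tr g^k|}{k}\in(0,1].
$$
The maximum exists, since the $k$-th term is at most $\frac1k$ and some power of $g$ is close to $1$.

For example, if $|\tr g|\ge\sqrt N$ then $\beta(g)=\log_N|\tr g|$. If the eigenvalues of $g$ are the $k$-th roots of unity, taken with equal multiplicities, then $\beta(g)=\frac1k$. For an intermediate example, let $0<a<1$ and let $g$ be proportional to the direct sum of $[N^a]$ cyclic shifts of size $3$ and one cyclic shift of size $N-3[N^a]$. Then $\tr g=\tr g^2=0$, and $\beta(g)=\frac a3+o(1)$.

The function $\tr g^k$ is a combination of boundedly many characters of degree at most $N^k$, so $E(g)$ cannot be much smaller than $\beta(g)$. The question is whether characters of large degree can give a larger exponent. We show that they cannot.

\subsection{Main results}

\begin{theorem}\label{main}
For every $\eta>0$ there is $N_0$ such that for $N\ge N_0$, all $g\in G$ and all irreducible characters $\chi$ of $G$,
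$$
|\chi(g)|\le\chi(1)^{\beta(g)+\eta}.
$$
The exponent is optimal for every $g$: one has $|E(g)-\beta(g)|\le\eta$.
\end{theorem}

The following consequence is immediate.

\begin{corollary}\label{cor1}
Let $m\ge1$ be an integer and $a\ge\frac1{m+1}$. If $|\tr g^k|\le N^{ka}$ for $1\le k\le m$, then $|\chi(g)|\le\chi(1)^{a+o(1)}$ for all $\chi$. In particular, for all $g$ and $\chi$,
$$
|\chi(g)|\le\chi(1)^{\max(\frac12,\log_N|\tr g|)+o(1)}.
$$
\end{corollary}

Thus the best value of $\alpha$ in \eqref{agkl} is $\frac12$, and $10^{-6}$ may be replaced by any $c<1$.

The error in Theorem \ref{main} is additive, so \eqref{agkl} is more precise when $\beta(g)$ is close to $1$. Together, the two results give

\begin{corollary}\label{cor2}
For $G=SU(N),Sp(N),SO(N)$ one has $1-E(g)=(1+o(1))(1-\beta(g))$ uniformly over all noncentral $g$.
\end{corollary}

Let $\mu_g$ be the invariant probability measure on the conjugacy class of $g$.

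\begin{corollary}\label{cor3}
Fix $m\ge1$ and $\eta>0$. For $g_1,\dots,g_m\in G$ put $\mu:=\mu_{g_1}*\dots*\mu_{g_m}$ and $\Sigma:=\sum_i(1-\beta(g_i))$. The following hold uniformly as $N\to\infty$.

(i) If $\Sigma\ge1+\eta$ then $\mu$ has a density which tends to $1$ in $L^2$.

(ii) If $\Sigma\le1-\eta$ and $g_1=\dots=g_m$ then $\|\mu\|_{L^2}\to\infty$.

(iii) If $\Sigma\ge2+\eta$ then the density of $\mu$ tends to $1$ in $L^\infty$. In particular, for large $N$ the product of the classes of the $g_i$ is all of $G$.
\end{corollary}

Section 2 turns the bound on traces into bounds for the characteristic polynomial of $g$. The next three sections deal with unitary groups. Section 3 treats highest weights with few diagonal hooks. Section 4, which contains the main step, treats highest weights with entries $O(N)$, and Section 5 removes this restriction. In Section 6 we pass to the other types and finish the proof of Theorem \ref{main}. Corollaries \ref{cor2} and \ref{cor3} are deduced in Section 7. The results of \cite{AGKL} are used only for Corollary \ref{cor2}.

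\begin{remark}
The division of representations into three ranges and the use of Giambelli's formula in the lowest range follow \cite{AGKL}. In the highest range we split the spectrum of $g$ in the Weyl character formula, an idea from \cite{AGL,AGKL}. In the middle range, where $\log\chi(1)$ has order $N^2$, \cite{AGKL} uses a flattening lemma, which gives an unspecified exponent. Our argument for this range is different.
\end{remark}

\begin{remark}
The function $\Phi$ below is a partial Legendre transform of the local entropy of lozenge tilings (\cite{CKP}), and Lemma \ref{phi}(ii) is closely related to the complex Burgers equation for their limit shapes (\cite{KO}). In these terms, Section 4 shows that the phases coming from $g$ multiply the local entropy of Gelfand--Tsetlin patterns by at most $\beta(g)$. No results on tilings are needed.
\end{remark}

\section{Bounds for the characteristic polynomial}

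\subsection{The function $\Phi$}
For $0\le\rho\le1$ and $a\in\R$ let
$$
\Phi(\rho,a):=\int_{-\pi\rho}^{\pi\rho}\log|1+e^{a+i\theta}|\,\frac{d\theta}{2\pi}.
$$

\begin{lemma}\label{phi}
(i) The function $\Phi$ is continuous and nonnegative. It is concave in $\rho$, and convex and $1$-Lipschitz in $a$. Also $\Phi(1,a)=\max(a,0)$ and $\Phi(\rho,a)=\rho a+\Phi(\rho,-a)$.

(ii) Let $\sigma:\R\to[0,1]$ be smooth and compactly supported, with integral $n>0$, and let $U:=\sigma*\log|\cdot|$. Then
$$
\lim_{Y\to+\infty}\left(\int_{-\infty}^Y\Phi(1-\sigma(x),U'(x))\,dx-n\log Y\right)=n-n\log n.
$$
\end{lemma}

\begin{proof}
(i) The integrand decreases in $|\theta|$, so $\Phi$ is concave in $\rho$. The first identity is Jensen's formula and the second is clear. As $\Phi(0,a)=0$, we get $\Phi\ge0$. Put $\Lambda(\zeta):=\int_{-\infty}^\zeta\log(1+e^v)\,dv$. This function is holomorphic in the strip $|\im\zeta|<\pi$ and continuous on its closure, and
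$$
\Phi(\rho,a)=\tfrac1\pi\im\Lambda(a+i\pi\rho).
$$
Hence $\Phi$ is harmonic in $(a,\pi\rho)$, and therefore convex in $a$. Moreover, for $\rho<1$ we have $\partial_a\Phi=\frac1\pi\arg(1+e^{a+i\pi\rho})\in[0,1]$.

(ii) The function $C(z):=\int\frac{\sigma(x)\,dx}{z-x}$ maps the upper half-plane into the strip $-\pi<\im C<0$, with boundary values $U'-i\pi\sigma$. Let $H(z):=\Lambda(i\pi+C(z))-\Lambda(i\pi)$. Since $\Lambda(i\pi)$ is real, the integrand is $\frac1\pi\im H(x)$. It vanishes for $x\ll0$. For $z=Ye^{i\theta}$, $0\le\theta\le\pi$, we have
$$
H=C(\log(-C)-1)+O(|C|^2)=\frac nz\left(\log\frac nY-1+i(\pi-\theta)\right)+O\left(\frac{\log Y}{Y^2}\right).
$$
Cauchy's theorem for the half-disk now gives $\frac1\pi\im\int_{-Y}^YH\,dx=n\log\frac Yn+n+o(1)$.
\end{proof}

\subsection{Flat elements}
Let $\log_N3\le\gamma\le1$. Call $g\in U(N)$ {\bf $\gamma$-flat} if
$$
|\tr g^k|\le(N^\gamma/3)^k\quad\text{for all }k\ge1.
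$$
Until the end of Section 5, $g$ is a $\gamma$-flat element with eigenvalues $z_1,\dots,z_N$, and $P(t):=\det(1-tg)$. All estimates are uniform in $g$ and $\gamma$. Implied constants are absolute unless we say otherwise.

\begin{lemma}\label{flat}
Let $|t|=r>0$ and $R:=r^{1/\gamma}$.

(i) One has $|P(t)|\le e(1+R)^{\gamma N}$. If $r<1$ then also $|P(t)|^{-1}\le e(1-R)^{-\gamma N}$.

(ii) If $r\ne1$ and $\Omega\subset\R/2\pi\Z$ has measure $2\pi\rho$, then
$$
\int_\Omega\log|P(re^{i\theta})|\,\frac{d\theta}{2\pi}\le1+\gamma N\Phi(\rho,\log R).
$$

(iii) For $0<\eta\le1$ there is $\tau>0$, depending only on $\eta$, such that every arc of length $\tau$ contains at most $(\gamma+\eta)N$ of the $z_i$.
\end{lemma}

\begin{proof}
Since $|P(t)|=r^N|P(1/\bar t)|$, by Lemma \ref{phi}(i) and continuity it is enough to consider $r<1$. The function
$$
F(t):=\frac1N\sum_i\frac1{1-z_it}=1+\frac1N\sum_{k\ge1}t^k\tr g^k
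$$
has real part $>\frac12$ in the unit disk. So $\omega:=\frac1F-1$ satisfies $|\omega|<1$ and $\omega(0)=0$.

Let $r_0:=N^{-\gamma}$. For $r\le r_0$, flatness gives $|\log P|\le\frac12$, which proves (i) and (ii) for such $r$. It also gives $|F-1|\le\frac1{2N}$, so that $|\omega|\le\frac1N=r_0^{1/\gamma}$. By the three circles theorem,
\begin{equation}\label{schwarz}
|\omega(t)|\le R\quad\text{for }r_0\le r<1.
\end{equation}
With $h(w):=\re\frac w{1+w}$ we have
\begin{equation}\label{radial}
r\partial_r\log|P(re^{i\theta})|=Nh(\omega(re^{i\theta})).
\end{equation}
For $|w|\le R$ one has $-\frac R{1-R}\le h(w)\le\frac R{1+R}$. Since $\frac{dr}r=\gamma\frac{dR}R$, integrating \eqref{radial} from $r_0$ gives (i).

For (ii) we use Littlewood's subordination principle (\cite{Li}): by \eqref{schwarz}, for any subharmonic $v$ the mean of $v\circ\omega$ over $|t|=r$ is at most the mean of $v$ over $|w|=R$. Take $v=\max(h-c,0)$ with $c=h(Re^{i\pi\rho})$, as is usual for Baernstein's star function (\cite{Ba}). Since $h(Re^{i\theta})$ decreases in $|\theta|$, we get
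$$
\int_\Omega h(\omega(re^{i\theta}))\frac{d\theta}{2\pi}\le c\rho+\int_{-\pi}^{\pi}v(Re^{i\theta})\frac{d\theta}{2\pi}=\int_{-\pi\rho}^{\pi\rho}h(Re^{i\theta})\frac{d\theta}{2\pi}=\partial_a\Phi(\rho,\log R).
$$
Now integrate from $r_0$ and use that $\Phi\ge0$.

For (iii) take $r=e^{-\eta}\ge r_0$. By \eqref{schwarz}, $\re F(t)\le\frac1{1-R}\le1+\frac\gamma\eta$. All terms $\re\frac1{1-z_it}$ are positive. As $\frac1{1-r}>\frac1\eta$, they exceed $\frac1\eta$ when $|\arg(z_it)|\le\tau$ for a suitable $\tau=\tau(\eta)$. The claim follows.
\end{proof}

\section{An upper bound for characters with few hooks}

\subsection{A bound for a single hook}
For a set $S\subset\Z$ with $n$ elements, put
$$
\chi_S(z_1,\dots,z_n):=\frac{\det(z_i^s)_{s\in S}}{\det(z_i^s)_{0\le s<n}},\qquad
d_S:=\frac{\Delta(S)}{\prod_{i<n}i!},\qquad
\Delta(S):=\prod_{s<s'}(s'-s),
$$
with $\chi_\emptyset=d_\emptyset=1$. The $\chi_S$ are the irreducible characters of $U(n)$ and the $d_S$ are their degrees. The highest weight $\lambda$ is given by $S=\{\lambda_i+n-i\}$. Translating $S$ changes neither $|\chi_S|$ nor $d_S$.

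Let $I:=\{0,\dots,N-1\}$. For $a\in\Z\setminus I$ define $c_{ab}$ by
\begin{equation}\label{rem}
z^a\equiv\sum_{b\in I}c_{ab}z^b\pmod{\det(z-g)}.
\end{equation}
For $x\in\Z$ let $y=y(x)\ge\frac12$ be the distance from $x+\frac12$ to $\{0,N\}$, and put
$$
V(x):=\begin{cases}
y\log\frac{N+y}y+N\log\frac{N+y}N,&x\notin I,\\[2pt]
y\log\frac Ny+(N-y)\log\frac N{N-y},&x\in I.
\end{cases}
$$

\begin{lemma}\label{hook}
$|c_{ab}|\le4e^2\,y(a)y(b)\,e^{\gamma(V(a)+V(b))}$.
\end{lemma}

\begin{proof}
Using the symmetry $g\mapsto g^{-1}$, $x\mapsto N-1-x$, we may assume that $a=N+p$ and $b=N-1-q$ with $p,q\ge0$. By Cramer's rule, $\pm c_{ab}$ is the Schur function of the hook $(p|q)$. So by \cite{M}, I.3, Example 9,
$$
\pm c_{ab}=\sum_{i=0}^q(-1)^ih_{p+1+i}e_{q-i}=\sum_{i=0}^p(-1)^ih_{p-i}e_{q+1+i},
$$
where $h_i$ and $(-1)^ie_i$ are the Taylor coefficients of $1/P$ and $P$. Put $R:=\frac{p+1/2}{N+p+1/2}$ and $R':=\frac{q+1/2}{N-q-1/2}$. By Lemma \ref{flat}(i) and Cauchy's estimate,
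$$
|h_i|\le e\left((1-R)^{-N}R^{-i}\right)^\gamma,\qquad|e_i|\le e\left((1+R')^N(R')^{-i}\right)^\gamma.
$$
For $i=p+\frac12$ and $i=q+\frac12$ respectively, the right-hand sides equal $e^{1+\gamma V(a)}$ and $e^{1+\gamma V(b)}$. If $R'\le R$, then each term of the first sum is bounded by the product of these two numbers. In this case $R'<1$, so there are $q+1\le2y(b)$ terms. If $R'>R$, the same bound holds for each of the $p+1\le2y(a)$ terms of the second sum.
\end{proof}

\subsection{A lower bound for the degree}
Call $x\in\Z$ {\bf left} if $x<\frac N2$ and {\bf right} otherwise. A set $S$ with $N$ elements is {\bf centered} if it has as many left elements as $I$. This can always be achieved by a translation. For centered $S\ne I$ put
$$
A:=S\setminus I,\qquad B:=I\setminus S,\qquad j=j(S):=|A|=|B|,
$$
$$
\cV(S):=\sum_{x\in A\cup B}V(x),\qquad\cE(S):=\sum_{x\in A\cup B}j\log\left(1+\frac{y(x)}j\right).
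$$
The $i$-th smallest value of $y$ on $A$ is at least $\frac i4$, and $\log(1+y)\le j\log(1+\frac yj)$. Hence
\begin{equation}\label{err}
j^2+\sum_{x\in A\cup B}\log(2y(x))=O(\cE(S)).
\end{equation}

\begin{lemma}\label{deg}
(i) For every $\eta>0$ there is $\delta>0$ such that $j(S)\le\delta N$ implies
$$
\cV(S)\le(1+\eta)\log d_S,\qquad\cE(S)\le\eta\log d_S.
$$

(ii) There is an absolute constant $c>0$ such that $\log d_S\ge cj(S)^2$.
\end{lemma}

\begin{proof}
(i) Let $Q(x):=\prod_{s\in I,\,s\ne x}|x-s|$. Then
$$
d_S=\frac{\prod_{a\in A}Q(a)}{\prod_{b\in B}Q(b)}\cdot\mathcal C,\qquad\mathcal C:=\frac{\Delta(A)\Delta(B)}{\prod_{a\in A,\,b\in B}|a-b|}.
$$
By the midpoint rule,
$$
\log Q(x)=\int_0^N\log|x+\tfrac12-t|\,dt+O(1)=N\log N-N\pm V(x)+O(1),
$$
with the minus sign for $x\in I$. So $\log d_S=\cV(S)+\log\mathcal C+O(j)$.

To estimate $\mathcal C$, divide each distance in it by $j$ if the two points are on the same side, and by $N$ otherwise. Since $A$ and $B$ have equally many left elements, this multiplies $\mathcal C$ by $j^j$. The normalized distances satisfy the following bounds.
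\begin{itemize}
\item Each factor in the denominator is at most $(1+\frac{y(a)}j)(1+\frac{y(b)}j)$.
\item The distances from a point of $A$ or $B$ to the larger points of the same set and side have product at least $j!/j^j\ge e^{-j}$.
\item The distances between left and right points of $A$ are at least $1$.
\item The distances from a left $b\in B$ to the right points of $B$ have product at least $4^{-j}$ if $y(b)\le\frac N4$. Otherwise their product is at least $j!/N^j\ge(4e)^{-j}(1+\frac{y(b)}j)^{-j}$.
\end{itemize}
Together with \eqref{err}, this gives $\log d_S\ge\cV(S)-O(\cE(S))$.

It remains to show that $j\log(1+\frac yj)=O(V/\log\frac1\delta)$ for $j\le\delta N$ and small $\delta$. If $y\le\sqrt\delta N$, then the left-hand side is at most $y$, while $V\ge y\log\frac Ny\ge\frac y2\log\frac1\delta$. If $y>\sqrt\delta N$, then the left-hand side is at most $\delta N(\log\frac1\delta+\log(1+\frac yN))$, while $V\ge\frac N2\log(1+\frac yN)\ge\frac14\sqrt\delta N$.

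(ii) Suppose that $A$ has $j'\ge\frac j2$ right elements; the other case is similar. Then $\lambda_i\ge j'$ for $i\le j'$, and $\lambda_i\le0$ for $i>\frac N2$. So Weyl's dimension formula gives $d_S\ge(1+\frac{j'}N)^{j'[N/2]}$.
\end{proof}

\begin{proposition}\label{few}
For every $\eta>0$ there is $\delta>0$ such that $|\chi_S(g)|\le d_S^{\gamma+\eta}$ for all centered $S$ with $j(S)\le\delta N$.
\end{proposition}

\begin{proof}
Substituting \eqref{rem} into the definition of $\chi_S$ gives Giambelli's formula $\chi_S(g)=\pm\det(c_{ab})_{a\in A,\,b\in B}$. So by Lemma \ref{hook} and \eqref{err},
$$
\log|\chi_S(g)|\le\gamma\cV(S)+O(\cE(S)).
$$
Now apply Lemma \ref{deg}(i).
\end{proof}

\section{An upper bound for highest weights of order $N$}

\begin{proposition}\label{box}
For every $K\ge1$ and $\eta>0$ there is $N_0$ such that for $N\ge N_0$ and every set $S$ of $N$ integers in an interval of length $KN$,
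$$
\log|\chi_S(g)|\le\gamma\log d_S+\eta N^2.
$$
\end{proposition}

We will remove the eigenvalues of $g$ in small groups and keep track of a smoothed version of $\log d_S$. Fix $0<\kappa<1$. In this section implied constants may depend on $K$ and $\kappa$, and $o(\cdot)$ refers to $N\to\infty$ with $K,\kappa$ fixed.

\subsection{The smoothed degree and the branching rule}
Fix a smooth even probability density $\psi_0$ supported in $[-\frac12,\frac12]$. Let $\psi$ be the convolution of $\frac1{\kappa N}\psi_0(\frac x{\kappa N})$ with the indicator of $[-\frac12,\frac12]$. For large $N$ it is supported in $[-\kappa N,\kappa N]$, and $\sum_{s\in\Z}\psi(x-s)=1$. The function $w:=\psi*\psi*\log|\cdot|$ satisfies
\begin{equation}\label{kern}
w(x)=O(\log N)\ \text{ for }x=O(N),\qquad w'=O(N^{-1}),\qquad w''=O(N^{-2}).
\end{equation}
For $S\subset\Z$ with $|S|=n\le N$ put
$$
\cD(S):=\frac12\sum_{s,s'\in S}w(s-s')-\frac12n^2\log n+\frac34n^2,\qquad\cD(\emptyset):=0.
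$$

Order the eigenvalues of $g$ by their arguments and split them into {\bf groups} according to the residue of the index modulo $[N^{3/4}]$. Each group has $m\sim N^{1/4}$ elements. The distribution function of the arguments in a group differs from that of the whole spectrum by $O(1/m)$.

Fix a group $g_1$, and let $P_1(t)=\sum_ip_it^i:=\det(1-tg_1)$, with $p_i=0$ for $i\notin[0,m]$. Let $m\le n\le N$ and $W:=[KN]+n$. For sets of integers $S\subset[0,W)$ and $S'\subset[0,W-m)$ with $n$ and $n-m$ elements, let $X$ and $X'$ be their complements in these intervals. Put
$$
M(S,S'):=\det(p_{x-x'})_{x\in X,\,x'\in X'}.
$$
Let $\lambda,\mu$ be the partitions corresponding to $S,S'$. By the dual Jacobi--Trudi formula (\cite{M}, I, (1.7) and (5.5)), $s_{\lambda/\mu}(g_1)=\det(e_{m-(x-x')}(g_1))$. Since $e_{m-i}(g_1)=\det(g_1)\overline{e_i(g_1)}$, this has the same absolute value as $M(S,S')$. So the branching rule gives, for every $g'\in U(n-m)$,
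\begin{equation}\label{branch}
|\chi_S(g_1\oplus g')|\le\sum_{S'}|M(S,S')|\,|\chi_{S'}(g')|.
\end{equation}

\subsection{A bound for short minors}
Let $L:=[N^{1/2}]$.

\begin{lemma}\label{minor}
Let $X_0,X_0'\subset\Z$ have $k$ elements each, and let $X_0$ lie among $L$ consecutive integers. Put $D:=\sum_{x\in X_0}x-\sum_{x'\in X_0'}x'$. Then uniformly for $a=O(1)$,
$$
\log\left|\det(p_{x-x'})_{x\in X_0,\,x'\in X_0'}\right|+\gamma aD\le mL\left(\gamma\Phi(\tfrac kL,a)+o(1)\right).
$$
\end{lemma}

\begin{proof}
Let $r:=e^{\gamma a}$. The left-hand side is $\log|\det(p_{x-x'}r^{x-x'})|$. We may assume that $X_0\subset[m,L+m)$. We may also assume that $X_0'\subset[0,L+m)$, since otherwise the determinant vanishes. Then it is a minor of the circulant matrix of size $L+m$ with eigenvalues $P_1(r\zeta)$, $\zeta^{L+m}=1$. A $k\times k$ minor is bounded by the product of the $k$ largest singular values. Hence the left-hand side is at most $\sum_{\zeta\in Z}\log|P_1(r\zeta)|$ for some set $Z$ of $k$ such roots of unity.

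Let $\epsilon:=N^{-1/8}$. Put $r':=re^{-\epsilon}$ if $r\le1$ and $r':=re^\epsilon$ otherwise. For $|z|=1$, the identity $|1-rz|^2=(1-r)^2+r|1-z|^2$ shows that $|1-rz|\le e^\epsilon|1-r'z|$. The function $\log|1-r'z|$ is $O(1/\epsilon)$-Lipschitz on the unit circle, and $\epsilon m\to\infty$. Therefore
$$
\tfrac1m\log|P_1(r\zeta)|\le\tfrac1N\log|P(r'\zeta)|+o(1).
$$
For the same reason, if $\Omega$ is the union of the arcs of length $\frac{2\pi}{L+m}$ centered at the points of $Z$, then
$$
\sum_{\zeta\in Z}\frac1N\log|P(r'\zeta)|=\frac{L+m}N\int_\Omega\log|P(r'e^{i\theta})|\frac{d\theta}{2\pi}+o(L).
$$
By Lemmas \ref{flat}(ii) and \ref{phi}(i), this is at most
$$
(L+m)\left(\tfrac1N+\gamma\Phi(\tfrac k{L+m},a)+\epsilon\right)+o(L)=L\left(\gamma\Phi(\tfrac kL,a)+o(1)\right),
$$
which proves the lemma.
\end{proof}

\subsection{A bound for one branching step}

\begin{lemma}\label{step}
$\log|M(S,S')|+\gamma\cD(S')\le\gamma\cD(S)+o(mN)$.
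\end{lemma}

\begin{proof}
Cut $\R$ into the intervals $J=[iL,(i+1)L)$, $i\in\Z$, and take the Laplace expansion of $M(S,S')$ along the sets of rows $X\cap J$. Each column has nonzero entries in at most two of these sets, so there are $e^{O(N)}$ nonzero terms. As $m\to\infty$, it suffices to prove the bound for one such term $\prod_JM_J$. Choose a nonzero monomial in each minor $M_J$. This gives a bijection $x\mapsto x'$ from $X$ to $X'$ with $0\le x-x'\le m$, which maps the rows of each $M_J$ to its columns. As measures on $\Z$,
$$
1_{S'}-1_S=\sum_{x\in X}(\delta_x-\delta_{x'})-1_{[W-m,W)}.
$$
By \eqref{kern}, the quadratic form with kernel $w$ takes the value $O(m^2\log N)$ on this measure.

Let $u(x):=\sum_{s\in S}w(x-s)$, so that $u'=O(1)$ and $u''=O(N^{-1})$. Let $a_J$ be the value of $u'$ at the left end of $J$. Taylor's formula gives
$$
\cD(S')-\cD(S)=\sum_Ja_J\sum_{x\in X\cap J}(x-x')-mu(W)+m(n\log n-n)+o(mN).
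$$
Define the step function $\rho(x):=1-|S\cap J|/L$ for $x\in J$, and apply Lemma \ref{minor} to each $M_J$ with $a=a_J$. The interval containing $W$ contributes $O(mL)$, so we obtain
\begin{equation}\label{theta}
\sum_J\log|M_J|+\gamma(\cD(S')-\cD(S))\le\gamma m\,(\Theta+n\log n-n)+o(mN),
\end{equation}
where
$$
\Theta:=\int_0^W\Phi(\rho(x),u'(x))\,dx-u(W).
$$
We must show that $\Theta\le n-n\log n+o(N)$.

We have $\Phi\ge0$ and $\Phi(1,u')\ge u'$, and $\rho=1$ on $[W+L,\infty)$. So for large $Y$,
$$
\Theta\le\int_{-\infty}^Y\Phi(\rho(x),u'(x))\,dx-u(Y)+O(L).
$$
Put $\sigma(x):=\sum_{s\in S}\psi(x-s)\in[0,1]$ and $U:=\sigma*\log|\cdot|$. Then $u'=\psi*U'$ and $U'=O(1)$. Using first the convexity of $\Phi$ in $a$, and then its nonnegativity and concavity in $\rho$, we get
\begin{align*}
\int_{-\infty}^Y\Phi(\rho(x),u'(x))\,dx&\le\int_{-\infty}^Y\int_\R\psi(x-t)\,\Phi(\rho(x),U'(t))\,dt\,dx\\
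&\le\int_{-\infty}^{Y+N}\Phi((\psi*\rho)(t),U'(t))\,dt.
\end{align*}
The difference $\psi*\rho-(1-\sigma)$ is $O(L/N)$, and it vanishes outside an interval of length $O(N)$. So replacing $\psi*\rho$ by $1-\sigma$ changes the last integral by $o(N)$. Finally let $Y\to\infty$. Since $u(Y)-n\log Y\to0$, Lemma \ref{phi}(ii) gives $\Theta\le n-n\log n+o(N)$. In view of \eqref{theta}, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{box}}
We may assume that $S\subset[0,KN]$. Apply \eqref{branch} and Lemma \ref{step} to all the groups in turn. Each sum has $e^{O(N)}=e^{o(mN)}$ terms, and the sizes of the groups add up to $N$. Thus
$$
\log|\chi_S(g)|\le\gamma\cD(S)+o(N^2).
$$
Now $w(x)\le\log(|x|+2\kappa N)$, and $\sum_{i<N}\log i!=\frac12N^2\log N-\frac34N^2+O(N\log N)$. Hence
$$
\cD(S)\le\log d_S+N^2\int_0^1\log\left(1+\frac{2\kappa}t\right)dt+O(N\log N).
$$
It remains to choose $\kappa$ so that the integral is less than $\frac\eta2$. \qed

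\section{An upper bound for arbitrary highest weights}

\subsection{A bound with error $O(N^2)$}
Consider the metric $f(x,x'):=\log(1+|x-x'|/N)$ on $\R$. If $T\subset\Z$, $|T|<N$ and $x\in\Z\setminus T$, then
\begin{equation}\label{add}
\log d_{T\cup\{x\}}-\log d_T=\sum_{s\in T}\log|x-s|-\log|T|!=\sum_{s\in T}f(x,s)+O(N).
\end{equation}
Indeed, both $\sum_s\log(1+\frac N{|x-s|})$ and $\log\frac{N^{|T|}}{|T|!}$ are $O(N)$. Consequently, for $|T|\le N$,
\begin{equation}\label{pairs}
\log d_T=f(T)+O(N|T|),\qquad f(T):=\sum_{s,s'\in T,\ s<s'}f(s,s').
\end{equation}
The formula $f(x,x')=\int_0^\infty(1-e^{-t|x-x'|/N})e^{-t}\frac{dt}t$ shows that $f$ is of negative type. That is, $f(x,x')=\|v_x-v_{x'}\|^2$ for some vectors $v_x$ in a Hilbert space (\cite{Sch}). Thus $f(T)=|T|\min_v\sum_{s\in T}\|v_s-v\|^2$. It follows that for any partition $S=\bigsqcup_iS_i$,
\begin{equation}\label{var}
\sum_if(S_i)\le\frac{\max_i|S_i|}{|S|}\,f(S).
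\end{equation}

\begin{lemma}\label{crude}
For every $0<\eta\le1$ there is $C_\eta$ such that for all sets $S$ of $N$ integers,
$$
\log|\chi_S(g)|\le(\gamma+\eta)\log d_S+C_\eta N^2.
$$
\end{lemma}

\begin{proof}
Let $\tau$ be as in Lemma \ref{flat}(iii). Cut the unit circle into $q=q(\eta)$ equal arcs of length at most $\tau$, and rotate this partition at random. Two eigenvalues at distance $r$ lie in different arcs with probability at most $qr$, and $r\log\frac1r\le1$. So for some rotation, the product $\Pi$ of the distances between eigenvalues in different arcs is at least $e^{-qN^2}$.

Let $g=\bigoplus_ig_i$ be the corresponding decomposition, with $g_i\in U(m_i)$ and $m_i\le(\gamma+\eta)N$. The Laplace expansion of the numerator of $\chi_S$ gives
$$
|\chi_S(g)|\le\Pi^{-1}\sum\prod_i|\chi_{S_i}(g_i)|\le\Pi^{-1}\sum\prod_id_{S_i}.
$$
The sum is over the at most $q^N$ partitions $S=\bigsqcup_iS_i$ with $|S_i|=m_i$. Now use \eqref{pairs} and \eqref{var}.
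\end{proof}

\subsection{A bound with error $o(N^2)$}

\begin{proposition}\label{all}
For every $0<\eta\le1$ there is $N_0$ such that for $N\ge N_0$ and all sets $S$ of $N$ integers,
$$
\log|\chi_S(g)|\le(\gamma+\eta)\log d_S+\eta N^2.
$$
\end{proposition}

\begin{proof}
Let $S$ be centered. Put $f_0(x):=f(x,\frac N2)$ and $H:=\sum_{s\in S}f_0(s)$. Every $s\in S$ has at least $[N/2]$ elements of $S$ on the opposite side, so \eqref{pairs} gives
\begin{equation}\label{height}
NH=O(N^2+\log d_S).
\end{equation}
We will choose $\delta$ small depending on $\eta$, and then $K\ge1$ large depending on $\delta$ and $\eta$. Let $T:=\{s\in S:|s-\frac N2|\le KN\}$, $A:=S\setminus T$ and $j:=|A|$.

Suppose first that $j>\delta N$. Then $H\ge\delta N\log K$. So for large $K$, \eqref{height} gives $C_{\eta/2}N^2\le\frac\eta2\log d_S$, and the claim follows from Lemma \ref{crude}.

Now let $j\le\delta N$. Substitute \eqref{rem} into the columns of the numerator of $\chi_S$ indexed by $A$. This expresses $\chi_S(g)$ as a sum of at most $N^j$ terms
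$$
\pm\prod_{a\in A}c_{a,b(a)}\cdot\chi_{T\cup B}(g),\qquad B=\{b(a):a\in A\}\subset I\setminus T,\quad|B|=j.
$$
We have $V(a)\le Nf_0(a)+N$ and $V(b)\le N$, so Lemma \ref{hook} gives
$$
\log|c_{ab}|\le\gamma Nf_0(a)+O(N+H).
$$
Add the points of $A$, or of $B$, to $T$ one at a time. By \eqref{add} and the inequality $|f(x,s)-f_0(x)|\le f_0(s)$, we get
$$
\log d_S=\log d_{T\cup B}+N\sum_{a\in A}f_0(a)+O(j(N+H)).
$$
Proposition \ref{box} applies to $T\cup B$. Combining these estimates with \eqref{height}, for large $N$ we obtain
$$
\log|\chi_S(g)|\le\gamma\log d_S+\tfrac\eta2N^2+O\left(\delta(N^2+\log d_S)\right).
$$
The implied constant is absolute, so this is enough for small $\delta$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Put $\gamma:=\beta(g)+\log_N24$. In proving the upper bound we may assume that $\gamma\le1$, since otherwise it is trivial for large $N$.

\subsection{Unitary groups}
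An element $g\in SU(N)$ is $\gamma$-flat. Let $S$ be centered, and let $\delta$ be given by Proposition \ref{few} for $\frac\eta2$. If $j(S)\le\delta N$, that proposition gives $|\chi_S(g)|\le d_S^{\gamma+\eta/2}$. Otherwise $\log d_S\ge c\delta^2N^2$ by Lemma \ref{deg}(ii), and for large $N$ the same bound follows from Proposition \ref{all}.

\subsection{Symplectic and orthogonal groups}
Let $n$ be the rank of $G$. Let $z_1^{\pm1},\dots,z_n^{\pm1}$ be the eigenvalues of $g$ in the vector representation, omitting one eigenvalue $1$ if $N$ is odd. Fix $c\in\{0,\frac12\}$ and a sign $\varsigma=\pm1$, and put $\phi_l(z):=z^l+\varsigma z^{-l}$. Consider sets $\mathcal L=\{l_1>\dots>l_n\}\subset c+\Z_{\ge0}$, with $0\notin\mathcal L$ if $\varsigma=-1$. Let $\mathcal L_0=\{l^0_1>\dots>l^0_n\}$ be the lowest such set, and put
$$
\vartheta_{\mathcal L}:=\frac{\det(\phi_l(z_i))_{l\in\mathcal L}}{\det(\phi_l(z_i))_{l\in\mathcal L_0}},\qquad
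d^*_{\mathcal L}:=\prod_{i<k}\frac{l_i^2-l_k^2}{(l_i^0)^2-(l_k^0)^2}.
$$
The function $\vartheta_{\mathcal L}$ is a polynomial in the $z_i+z_i^{-1}$. Let $\lambda_i:=l_i-l^0_i$, and let $S$ be the centered set corresponding to the weight $(\lambda_1,\dots,\lambda_n,-\lambda_n,\dots,-\lambda_1)$ of $U(2n)$.

\begin{lemma}\label{cmp}
$2\log d^*_{\mathcal L}=\left(1+O(\frac{\log n}n)\right)\log d_S$.
\end{lemma}

\begin{proof}
Put $h_{ik}:=2n+1-i-k$. Apart from common factors, $d_S$ and $(d^*_{\mathcal L})^2$ are equal to
$$
\prod_{i,k}\left(1+\frac{\lambda_i+\lambda_k}{h_{ik}}\right)\qquad\text{and}\qquad\prod_{i\ne k}\left(1+\frac{\lambda_i+\lambda_k}{l_i^0+l_k^0}\right),
$$
and $|l_i^0+l_k^0-h_{ik}|\le1$. Let $f_i:=\log(1+\frac{\lambda_i}{2n})$, so that $\log d_S\ge n\sum_if_i$. By concavity of the logarithm, the pair $(i,k)$ contributes $O(n(f_i+f_k)/h_{ik}^2)$ to $\log d_S-2\log d^*_{\mathcal L}$ if $i\ne k$, and $O(nf_i/h_{ii})$ if $i=k$. The total is $O(\sum_i\frac{nf_i}{n+1-i})$. As the $f_i$ decrease, this is $O(\log n\cdot\sum_if_i)$ by Chebyshev's sum inequality.
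\end{proof}

\begin{lemma}\label{bcd}
For every $\eta>0$ and large $n$, one has $|\vartheta_{\mathcal L}|\le(d^*_{\mathcal L})^{\gamma+\eta}$ for all $\mathcal L$.
\end{lemma}

\begin{proof}
Let $\tilde g$ be the diagonal matrix whose entries are the $z_i^{\pm1}$ together with the common zeros of all $z^c\phi_l$. These zeros are $\pm1$ if $(c,\varsigma)=(0,-1)$ and $-\varsigma$ if $c=\frac12$; there are none if $(c,\varsigma)=(0,1)$. Then $\tilde g$ has size $\tilde N=2l_1^0+2$. It is $\gamma$-flat, since $|\tr\tilde g^k|\le4N^{k\beta(g)}$. Let $\tilde I$ be the set of $\tilde N$ integers from $c-1-l^0_1$ to $c+l^0_1$. The identities below are derived for generic $z_i$ and hold in general by continuity. We may assume that $\mathcal L\ne\mathcal L_0$. Take $\delta$ small depending on $\eta$.

Suppose that $j(S)\le2\delta n$. For $a\in\mathcal L\setminus\mathcal L_0$ write $\phi_a=\sum_{b\in\mathcal L_0}c'_{ab}\phi_b$ at the points $z_1,\dots,z_n$. Then $\vartheta_{\mathcal L}=\pm\det(c'_{ab})$, where $b\in\mathcal L_0\setminus\mathcal L$. After multiplication by $z^c$, this expansion holds at all eigenvalues of $\tilde g$, and its right-hand side has exponents in $\tilde I$. So $c'_{ab}$ is the coefficient of $z^{c+b}$ (or half of it, if $b=0$) in the remainder of $z^{c+a}+\varsigma z^{c-a}$, taken as in \eqref{rem} with $\tilde I$ in place of $I$.

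The values of $y$ for $c+a$ and $c+b$ relative to $\tilde I$ equal those of the corresponding right points of $A\cup B$ for $S$. The point $c-a$ either lies outside $\tilde I$ and has a smaller value of $y$ than $c+a$, or is the lowest point of $\tilde I$ and contributes nothing. Also, $V$ is increasing in $y$ and homogeneous of degree $1$ in $(y,N)$. So replacing $2n$ by $\tilde N$ multiplies $V$ by at most $1+\frac1n$. Thus Lemma \ref{hook} and \eqref{err} give
$$
2\log|\vartheta_{\mathcal L}|\le(1+\tfrac1n)\gamma\cV(S)+O(\cE(S)).
$$
We conclude by Lemmas \ref{deg}(i) and \ref{cmp}.

Now suppose that $j(S)>2\delta n$, so that $\log d_S$ is at least a positive constant times $n^2$. Take the $2n$ Laurent polynomials $z^c\phi_l$, $z^{c-1}\phi_l$ for $l\in\mathcal L$, together with the first $\tilde N-2n$ of the functions $1,z$. The determinant of their values at the eigenvalues of $\tilde g$ is $\det(\phi_l(z_i))^2$ times a generically nonzero factor independent of $\mathcal L$. For $\mathcal L=\mathcal L_0$ all exponents lie in $\tilde I$, so this determinant is a nonzero integer multiple of $\det(z^s)_{s\in\tilde I}$, where $z$ runs over the eigenvalues. Expanding the columns, we get
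$$
|\vartheta_{\mathcal L}|^2\le4^n\max_{S'}|\chi_{S'}(\tilde g)|.
$$
Here $S'$ consists of one of the numbers $c\pm l$ and one of the numbers $c-1\pm l$ for each $l\in\mathcal L$, and of $\tilde N-2n$ extra points from $\{0,1\}$. By Proposition \ref{all} and Lemma \ref{cmp}, it suffices to show that
\begin{equation}\label{sym}
\log d_{S'}\le\left(1+O(\tfrac1n)\right)\log d_S+O(n\log n).
\end{equation}

The extra points contribute $O(n\log n+\sum_if_i)$ to $\log\Delta(S')$, with $f_i$ as in the proof of Lemma \ref{cmp}. So we may discard them. Let $\mathcal F(\nu):=\frac12\iint\log(1+|x-x'|)\,d\nu\,d\nu$. For $O(n)$ distinct integers, $\mathcal F$ differs from $\log\Delta$ by $O(n\log n)$, and moving each point by $O(1)$ changes $\mathcal F$ by $O(n\log n)$. Translate $S$ so that it is symmetric about $0$. Moving the points of $S'$ by $O(1)$, we obtain a measure $\nu$ whose average with its reflection is $1_S$. The kernel of $\mathcal F$ is of negative type, so $\mathcal F$ is concave on measures of given mass. Hence $\mathcal F(\nu)\le\mathcal F(1_S)$, which gives \eqref{sym}.
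\end{proof}

By Weyl's character and dimension formulas, each irreducible character $\chi$ of $G$ is a sum of at most two terms $\pm q\,\vartheta_{\mathcal L}$. Here $\mathcal L$ consists of the absolute values of the coordinates of the highest weight plus the Weyl vector. There are three possibilities for $q$:
\begin{itemize}
\item $q=1$, and $\chi(1)\ge d^*_{\mathcal L}$;
\item for spinorial $\chi$, $q$ is $\prod_i(z_i^{1/2}\pm z_i^{-1/2})$ or half of it, and $\chi(1)\ge2^{n-1}d^*_{\mathcal L}$;
\item in type $D_n$ with $(c,\varsigma)=(0,-1)$, $q=\frac12\prod_i(z_i-z_i^{-1})$, and $\chi(1)=\frac12\binom{2n}nd^*_{\mathcal L}$.
\end{itemize}
Apply Lemma \ref{flat}(i) at $t=\pm1$ to the $\gamma$-flat matrix with eigenvalues $z_i^{\pm1}$. It gives $|q|\le e\,2^{\gamma n}$ in the second case and $|q|\le e\,4^{\gamma n}$ in the third. Since $\chi(1)\ge N$ for $\chi\ne1$ and large $N$, Lemma \ref{bcd} implies the upper bound of Theorem \ref{main}.

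\subsection{The lower bound}
First, $E(g)\ge0$. Indeed, the generating function of the characters with highest weights $a\omega_1$, $a\ge0$, is $\det(1-tg)^{-1}$, multiplied by $1-t^2$ in the orthogonal case. It has a pole on the unit circle. So its coefficients do not tend to $0$, while the degrees tend to infinity.

We may therefore assume that $\beta:=\beta(g)>\eta$. Then $|\tr g^k|=N^{k\beta}$ for some $k<1/\eta$. The number $\tr g^k$ is the trace of $g^{\otimes k}$ composed with a cyclic permutation of the factors. For $N>2k$, by Schur--Weyl and Brauer duality, the $k$-th tensor power of the vector representation has at most $(2k)!$ irreducible summands. So for large $N$ one of them has a character $\chi$ with
$$
|\chi(g)|\ge\frac{N^{k\beta}}{(2k)!}>N^{k(\beta-\eta)}\ge\chi(1)^{\beta-\eta}.
$$
This $\chi$ is nontrivial, since $|\chi(g)|>1$. Hence $E(g)\ge\beta-\eta$. \qed

\section{Proofs of Corollaries \ref{cor2} and \ref{cor3}}

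\subsection{Proof of Corollary \ref{cor2}}
We may assume that $\alpha<\frac12$ in \eqref{agkl}. If $t>n^{1-\alpha}$, then $\beta(g)=\log_Nt$ for large $N$, and the claim is \eqref{agkl}. Otherwise $1-\beta(g)\ge\alpha$, and the claim follows from Theorem \ref{main}. \qed

\subsection{Proof of Corollary \ref{cor3}}
We need the known fact that $\sum_{\chi\ne1}\chi(1)^{-s}\to0$ as $N\to\infty$ for every $s>0$ (cf.\ \cite{GLM,AGKL}). Here is a short proof. Let $\chi$ have highest weight $\sum_ia_i\omega_i$. Each node $i$ of the Dynkin diagram lies on a chain of at least $n-1$ nodes. Let $m_i\ge1$ be its position counted from the nearer end. Apply the inequality of arithmetic and geometric means to the factors of Weyl's dimension formula which correspond to sums of consecutive simple coroots. This gives
$$
\chi(1)\ge\prod_i(1+a_i)^{v_i},\qquad v_i:=\sum_{1\le h\le(n-1)/2}\frac{\min(h,m_i)}h.
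$$
Since $v_i\ge\max(m_i,\log n)-O(1)$, we get $\sum_\chi\chi(1)^{-s}\le\prod_i\zeta(sv_i)\to1$.

Now put $r_\chi:=\prod_i|\chi(g_i)|/\chi(1)^m$. By the Peter--Weyl theorem,
$$
\|\mu-1\|_{L^2}^2=\sum_{\chi\ne1}\chi(1)^2r_\chi^2,\qquad\|\mu-1\|_{L^\infty}\le\sum_{\chi\ne1}\chi(1)^2r_\chi.
$$
By Theorem \ref{main}, $r_\chi\le\chi(1)^{-\Sigma+\eta/2}$ for large $N$, which gives (i) and (iii). In case (ii), the lower bound in Theorem \ref{main} provides $\chi\ne1$ with $\chi(1)r_\chi\ge\chi(1)^{\eta/2}\ge N^{\eta/2}$. \qed

\end{document}
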